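# Quaternionic symmetry, parity vanishing and Bogomolov decomposition for symplectic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the multiplicative group of the quaternions acts continuously on the hyperkähler cone of every symplectic singularity. In particular, the canonical Reeb field is quasi-regular, as conjectured by Namikawa and Odaka, and every symplectic singularity is a cone with a symplectic form of weight two. We deduce that the local intersection cohomology of any symplectic leaf closure, with coefficients in any local system, vanishes in odd degrees. We also settle Namikawa's Bogomolov decomposition problem, which Nagaoka solved for hypertoric varieties. The answer is positive for the canonical grading and negative for arbitrary gradings.

## 1. Introduction

A *symplectic variety* is a normal complex algebraic variety $X$ whose regular locus $X^\circ$ carries a symplectic form $\sigma$ that extends to a regular form on a resolution [Be]. It is *conical* if it is affine and has a $\mathbb C^*$-action with positive weights for which $\sigma$ is homogeneous.

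Namikawa [Nam, §7] asked whether conical symplectic varieties obey the structure theory of compact hyperkähler manifolds. Is $\pi_1(X^\circ)$ finite? Does the universal cover split into *irreducible* factors, meaning factors whose homogeneous symplectic form is unique up to a scalar? Nagaoka [Nag] answered both questions for hypertoric varieties with their standard grading. These varieties are hyperkähler quotients, so they come with a grading of weight two and an action of the nonzero quaternions $\mathbb H^*$. We show that every symplectic singularity has these structures.

**Definition.** A *hyperkähler cone* is an affine symplectic variety $(X=\operatorname{Spec}R,\sigma)$ of dimension $N=2n$ with the following data.

* A grading $R=\bigoplus_{w\in\mathbb R_{\ge0}}R_w$ with $R_0=\mathbb C$. We write $E$ for its Euler derivation and $o$ for the vertex, and we fix generators $z_1,\dots,z_m$ of weights $w_a>0$.
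* A plurisubharmonic (psh) function $\rho$ on $X$ that is smooth on $X^\circ$, satisfies $E\rho=\rho$, and lies between two positive multiples of $\sum|z_a|^{2/w_a}$.
* A hyperkähler structure $(g,I,J,K)$ on $X^\circ$, where $I$ is the given complex structure, $\omega_I=i\partial\bar\partial\rho$ and $\sigma=\omega_J+i\omega_K$.

The weights may be irrational, and $\rho$ is not assumed continuous.

### Previously known results

Braun [Br] proved that the regular part of a klt germ has finite fundamental group. Hence every conical symplectic variety has a *universal cover*, which is again conical symplectic [Nag, 2.6].

Building on work of Namikawa and Odaka [NO], Xu and Zhuang [XZ2] proved Kaledin's conjecture that symplectic singularities are conical. Odaka then proved the following, using the metrics of [LiC, Ng].

**Theorem 0** ([Od, Theorems 1.1 and 1.2, Corollary 1.3, Lemma 2.1]).

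1. *Every germ of a symplectic variety is analytically isomorphic to the germ of a hyperkähler cone at its vertex. The grading is canonical: its valuation minimizes the normalized volume.*
2. *On a hyperkähler cone, every algebraic $p$-form of weight $p$ on $X^\circ$ is parallel.*

For a smooth germ, the cone is flat $\mathbb C^N$.

Namikawa and Odaka conjectured that the canonical grading comes from a $\mathbb C^*$-action [NO, Conjecture 4.11]. Under additional hypotheses, which cover cones with an isolated singularity, they proved this and obtained an action of $\mathbb H^*$ on $X^\circ$ [NO, §6.4]. The general case is left open in [Od]. The difficulty is that $X^\circ$ is incomplete, so the local quaternionic flows might run into the singular locus.

### New results

**Theorem A.** *Let $X$ be a hyperkähler cone.*

1. *All weights are integers. Thus $E$ generates a conical $\mathbb C^*$-action for which $\sigma$ has weight $2$.*
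2. *This action extends to a continuous semialgebraic action of $\mathbb H^*$ on all of $X$. The subgroup $SU(2)$ preserves $X^\circ$, acts on it by isometries, and rotates its complex structures. The function $\rho$ is continuous and semialgebraic.*
3. *The quaternion $j$ acts by an antiholomorphic algebraic automorphism. More precisely, $f\mapsto\overline{f\circ j}$ is an antilinear graded automorphism of $R$ whose square is $(-1)^k$ on $R_k$.*

Part 1 proves the Namikawa–Odaka conjecture. It follows that the normalized volume minimizer of any symplectic singularity is divisorial, and that its local volume is rational.

The extension of the action across the singular locus has the following topological consequence.

**Theorem B.** *Let $V$ be a symplectic variety.*

1. *For every symplectic leaf $S$ and every complex local system $L$ of finite rank on $S$, the cohomology sheaves of $\mathrm{IC}(\overline S,L)$ vanish in odd degrees.*
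2. *If $V$ is conical, then $IH^k(V)$ vanishes for odd $k$ and has Hodge type $(k/2,k/2)$ for even $k$. Only types $(p,p)$ occur in the mixed Hodge structure on $H^*(V^\circ)$.*
3. *If $V$ is conical, the category of complex perverse sheaves constructible along its symplectic leaves is semisimple.*

Parity vanishing was known for $\mathrm{IC}(V)$ when $V$ has a symplectic resolution [Ka], for nilpotent orbit closures [Lu], and for hypertoric varieties [PW]. For isolated singularities it follows from Theorem 0 and [GS]. Theorem B needs no resolution, group action or restriction on the singular locus.

**Theorem C.** *Let $(X,\sigma)$ be the universal cover of a conical symplectic variety, with conical action $\lambda$. Then $(X,\sigma)$ has a hyperkähler cone structure and a $\lambda$-equivariant decomposition into hyperkähler cones*
$$(X,\sigma)\cong(X_1,\sigma_1)\times\dots\times(X_r,\sigma_r),$$
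*where each $X_\alpha$ is either flat $\mathbb C^2$ or has holonomy $Sp(\tfrac12\dim X_\alpha)$. For the grading of Theorem A, every algebraic $2$-form of weight $2$ on $X_\alpha^\circ$ is a multiple of $\sigma_\alpha$.*

So [Nam, Problem 7.3] has a positive answer for the canonical grading. Example 7.2 shows that it has a negative answer for some other gradings.

## 2. Preliminaries

Let $X\subset\mathbb C^m$ be a hyperkähler cone. Put
$$Z=X\setminus X^\circ,\qquad \omega=\omega_I,\qquad \Delta=\operatorname{tr}_\omega i\partial\bar\partial,\qquad B_s=\{x\in X^\circ:\rho(x)<s\}.$$
The sets $B_s$ are relatively compact in $X$. The measure $\mu=\omega^N$ is a constant multiple of $\sigma^n\wedge\bar\sigma^n$, so it has locally bounded density on any resolution.

Choose generators $f_l$ of the ideal of $Z$ and set $\Psi=\log\sum|f_l|^2$. Let $\eta:\widetilde X\to X$ be a log resolution of this ideal that is an isomorphism over $X^\circ$.

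We use three standard facts. A psh function on $X$ is locally the restriction of a psh function on an open subset of $\mathbb C^m$. Its value at any point is its upper limit from $X^\circ$. By normality, homogeneous holomorphic functions and forms on $X^\circ$ are algebraic.

Applying $\bar\partial$ to $E\rho=\rho$ gives $\nabla\rho=E+\bar E$. Hence
$$\operatorname{Hess}\rho=g,\qquad|\nabla\rho|^2=2\rho,\qquad\Delta\rho=N,$$
and $\sigma$ has weight $2$. Let $\mathbb H$ act on $TX^\circ$ through $I,J,K$, and put $\xi_q=q\nabla\rho$ for $q\in\mathbb H$. Then
$$\nabla\xi_q=q,\qquad[\xi_p,\xi_q]=-\xi_{pq-qp},\qquad|\xi_q|=|q|\sqrt{2\rho}.\tag{1}$$
These fields form an infinitesimal left action of $\mathbb H^*$. For imaginary $q$, the field $\xi_q$ is Killing, preserves $\rho$, and rotates $I,J,K$. The flow of $\xi_i$ is $z_a\mapsto e^{itw_a}z_a$.

The next lemma reconciles Theorem 0 with a given conical action. It is not needed for Theorem A.

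**Lemma 2.1.** *A conical symplectic variety $(X,\sigma)$ with conical action $\lambda$ has a hyperkähler cone structure such that $\lambda$ commutes with $E$ and $\lambda(S^1)$ preserves $\rho$.*

*Proof.* By [XZ2, Theorem 1.2] and [Od, Theorem 1.2, Corollary 1.3], $X$ is a hyperkähler cone with the same vertex, for some symplectic form. The valuation $v$ of its grading is $\lambda$-invariant, by uniqueness of the minimizer [XZ1]. Let $\lambda_0$ be the induced action on $\operatorname{gr}_vR=R$.

The automorphisms of the completion $\widehat R$ that preserve $v$ form the semidirect product of the graded automorphism group and a pro-unipotent group. Since $\mathbb C^*$ is linearly reductive, $\lambda$ and $\lambda_0$ are conjugate in this group. Both have positive weights, so for both, $R$ is the algebra of finite vectors in $\widehat R$. The conjugating automorphism therefore preserves $R$. We may thus assume that $\lambda$ commutes with $E$. We then choose the Ricci-flat cone potential $\rho$ to be $\lambda(S^1)$-invariant; see [LiC, Theorem 2.9] and [Od, (H3)].

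The component $\sigma_0$ of $\sigma$ of lowest $E$-weight is nondegenerate [XZ2, Theorem 1.1]. It therefore has weight $2$, and it is parallel by [Od, Theorem 1.1]. Write $\operatorname{Re}\sigma_0=g(A\cdot,\cdot)$. Then $J=A(-A^2)^{-1/2}$ is a parallel orthogonal complex structure anticommuting with $I$. The form $\omega_J+i\omega_{IJ}$ has the same $\lambda$-weight as $\sigma$. By [Nam, Theorem 3.1], two symplectic forms of the same nonzero weight differ by a $\lambda$-equivariant automorphism. Transport the structure by this automorphism. ∎

## 3. Two estimates

We show that regular functions are Lipschitz for $g$, and that $Z$ has cutoff functions of very small energy.

**Lemma 3.1.** *There is a constant $C$ such that every bounded smooth $u\ge0$ on $B_2$ with $\Delta u\ge0$ satisfies*
$$\sup_{B_1}u\le C\|u\|_1,\qquad\text{where }\|u\|_1=\int_{B_2}u\,d\mu.$$

*Proof.* We use an auxiliary Monge–Ampère equation, in the spirit of [GPT]. We claim that for each nonempty open $U\subset B_2$ there is a psh function $\psi$ on $B_2$ with
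$$-C\mu(U)^{1/(2N)}\le\psi\le0,\qquad\Delta\psi\ge N\ \text{ on }U.\tag{2}$$

Resolve the projective closure of $X$ without changing $X^\circ$. Let $\theta$ be the pullback of the Fubini–Study form, and let $dV$ be a smooth volume form. Write $\mu(U)^{-1/2}1_U\,\mu=F\,dV$. The $L^2$ norm of $F$ is bounded independently of $U$. By the uniform estimate for semipositive big classes [BEGZ, Theorem 4.1], the equation
$$(\theta+i\partial\bar\partial\varphi)^N=c(1+F)\,dV,\qquad\sup\varphi=0,$$
has a $\theta$-psh solution with $|\varphi|\le C$. The normalizing constant $c$ is bounded above and away from zero. For suitable uniform constants $C',C''$, the function
$$\psi=C'\mu(U)^{1/(2N)}\big(\varphi+\log(1+|z|^2)-C''\big)$$
has the bounds in (2) and satisfies $(i\partial\bar\partial\psi)^N\ge\omega^N$ on $U$. The mixed Monge–Ampère inequality [Di] gives $\Delta\psi\ge N$ on $U$ in the sense of distributions. This proves the claim.

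Let $M(s)=\sup_{B_s}u$. For $1\le s<t<2$ and $\kappa>0$, put
$$U=B_t\cap\{u>\kappa\},\qquad b=\Big(\frac{(\rho-s)_+}{t-s}\Big)^3.$$
On $B_t$ we have $\Delta b\le C_1(t-s)^{-2}$. Thus
$$h=u-\kappa-M(t)\,b+C_1M(t)(t-s)^{-2}\psi$$
is bounded and subharmonic on $U$. Its upper limit is nonpositive at every boundary point of $U$ in $X^\circ$. For $\delta>0$, the function $h+\delta\Psi$ is subharmonic and tends to $-\infty$ along $Z$. The maximum principle, followed by $\delta\to0$, gives $h\le0$. Since $\mu(U)\le\|u\|_1/\kappa$, we obtain
$$M(s)\le\kappa+C(t-s)^{-2}\big(\|u\|_1/\kappa\big)^{1/(2N)}M(t).$$
This also holds if $U$ is empty. A suitable choice of $\kappa$ gives
$$M(s)\le\tfrac12M(t)+C(t-s)^{-4N}\|u\|_1.$$
Iterate along $s_l=2-\tau^l$, where $\tau\in(0,1)$ satisfies $\tau^{4N}>1/2$. Since $M$ is bounded, the lemma follows. ∎

**Proposition 3.2.** *For every $f\in R$, the norm $|df|_g$ is bounded on each $B_s$.*

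The analogous statement for compact singular Kähler–Einstein spaces is proved in [CC+]. Our proof uses second differences along automorphisms, an idea from [BT].

*Proof.* By homogeneity it suffices to treat $B_1$. The Hamiltonian field $H_f$ is the restriction of a polynomial vector field on $\mathbb C^m$. On any fixed compact set, its flow $\Phi_\zeta$ is defined for small complex times $\zeta$. It preserves $X^\circ$ and $\mu$. For small $t>0$, define on $B_2$
$$u_t=\frac1{t^2}\Big(\frac1{2\pi}\int_0^{2\pi}\rho\circ\Phi_{te^{i\vartheta}}\,d\vartheta-\rho\Big).$$
This function is smooth and bounded. It is nonnegative because $\rho$ is psh. The Kähler forms $\Phi_\zeta^*\omega$ and $\omega$ have the same volume form, so the arithmetic–geometric mean inequality gives $\Delta(\rho\circ\Phi_\zeta)\ge N$. Hence $\Delta u_t\ge0$.

Choose $0\le\chi\in C_c^\infty(\mathbb C^m)$ equal to $1$ on $B_2$. For small $t$, the function $u_t$ is defined and nonnegative on $X^\circ\cap\operatorname{supp}\chi$. Invariance of $\mu$ gives
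$$\int\chi u_t\,d\mu=\int\frac{\rho}{t^2}\Big(\frac1{2\pi}\int_0^{2\pi}\chi\circ\Phi_{-te^{i\vartheta}}\,d\vartheta-\chi\Big)d\mu.$$
By Taylor's formula, the right side is bounded independently of $t$. Lemma 3.1 now bounds $u_t$ uniformly on $B_1$.

As $t\to0$, the function $u_t$ tends pointwise to $\partial\bar\partial\rho(H_f,\overline{H_f})$. This is a constant multiple of $|df|_g^2$, because $\sigma=\omega_J+i\omega_K$. ∎

Put $\chi_k=\min\{1,(-\Psi/k-1)_+\}$. This function is $0$ where $\Psi\ge-k$ and $1$ where $\Psi\le-2k$.

**Lemma 3.3.** *For every $s$,*
$$\lim_{k\to\infty}k\int_{B_s}|\nabla\chi_k|^2\,d\mu=0.$$

*Proof.* On $\widetilde X$ we have $i\partial\bar\partial\Psi=2\pi[D]+\beta$, where $\beta$ is smooth and $D$ is an effective divisor over $Z$. Since $\rho$ is locally bounded, the measure
$$\nu=(i\partial\bar\partial\rho)^{N-1}\wedge i\partial\bar\partial\Psi$$
is defined on $\widetilde X$, and it is weakly continuous under decreasing approximation of the potentials [De, Chapter III, §§3–4].

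We claim that $\nu$ gives no mass to $D$. The term $(i\partial\bar\partial\rho)^{N-1}\wedge\beta$ does not charge pluripolar sets. On a component $D'$ of $D$, the function $\rho$ is locally a decreasing limit of pullbacks of smooth psh functions from $\mathbb C^m$. The map $\eta|_{D'}$ has rank at most $\dim Z\le N-2$. Hence $(i\partial\bar\partial\rho|_{D'})^{N-1}=0$, which proves the claim.

Let $h_k$ be the convex $C^1$ function that is the identity on $[-k,\infty)$, has second derivative $1/k$ on $(-2k,-k)$, and is constant on $(-\infty,-2k]$. The psh functions $h_k(\Psi)$ decrease to $\Psi$. So the measures $\nu_k=(i\partial\bar\partial\rho)^{N-1}\wedge i\partial\bar\partial h_k(\Psi)$ converge weakly to $\nu$.

Let $Q=\eta^{-1}(\overline{B_s})$. For every $a$,
$$\limsup_k\nu_k\big(Q\cap\{\Psi\le-k\}\big)\le\nu\big(Q\cap\{\Psi\le-a\}\big).$$
By the claim, the right side tends to $0$ as $a\to\infty$. Finally, on $\{-2k<\Psi<-k\}$ we have
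$$\nu_k\ge k^{-1}\,i\partial\Psi\wedge\bar\partial\Psi\wedge\omega^{N-1}=c_N\,k\,|\nabla\chi_k|^2\mu$$
with $c_N>0$. ∎

## 4. The action on the regular locus

Identify $SU(2)$ with the unit quaternions. For imaginary $v$, let $\phi_v$ be the time-one flow of $\xi_v$, wherever it is defined in $X^\circ$. It is injective and preserves $\rho$ and $\mu$.

By (1), the vectors $(q\gamma,\xi_q(x))$, for $q$ imaginary, span a foliation $\mathcal F$ of $SU(2)\times X^\circ$. Its leaves project to $SU(2)$ by local diffeomorphisms. The point $(\exp v,\phi_v(x))$ lies on the leaf through $(1,x)$. Consequently, along any path $v(t)$,
$$\frac d{dt}\phi_{v(t)}(x)=\xi_{q(t)},\qquad q(t)=\Big(\frac d{dt}\exp v(t)\Big)\big(\exp v(t)\big)^{-1}.\tag{3}$$
Moreover $|q(t)|\le|v'(t)|$.

Consider the real two-plane $\mathfrak p=\mathbb Cj$. Let $r(x)\in(0,2]$ be the largest radius at most $2$ such that $\phi_v(x)$ is defined on the disc
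$$D_x=\{v\in\mathfrak p:|v|<r(x)\}.$$
The function $r$ is lower semicontinuous.

**Proposition 4.1.** *We have $r(x)=2$ for almost every $x$.*

*Proof.* Since the flows preserve $\rho$ and $\mu$, Fubini's theorem gives
$$\int_{B_s}\int_{D_x}k|\nabla\chi_k|^2(\phi_vx)\,dv\,d\mu(x)\le4\pi k\int_{B_s}|\nabla\chi_k|^2\,d\mu.$$
The right side tends to $0$ by Lemma 3.3. By (1) and (3), the map $v\mapsto\phi_v(x)$ has bounded differential on $D_x$. Put $F_k(v)=\chi_k(\phi_vx)$. Fatou's lemma shows that, for almost every $x$,
$$\liminf_{k\to\infty}k\int_{D_x}|\nabla F_k|^2\,dv=0.\tag{4}$$

Suppose that $r(x)<2$. There is then a point $v_0\in\partial D_x$ at which $\phi_{v_0}(x)$ is undefined. As $t\uparrow1$, the curve $\phi_{tv_0}(x)$ leaves every compact subset of $X^\circ$ while staying in a level set of $\rho$. So every $f_l$ tends to $0$ along it. By Proposition 3.2, the functions $v\mapsto f_l(\phi_vx)$ are Lipschitz on $D_x$. Therefore
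$$\Psi(\phi_vx)\le2\log|v-v_0|+C.$$

It follows that $F_k=1$ where $|v-v_0|\le ce^{-k}$, for some $c>0$. For large $k$, we also have $F_k=0$ on the disc $|v|\le r(x)/2$. The rays from $v_0$ that meet this smaller disc fill an angle $\pi/3$. On each such ray, with $t=|v-v_0|$, the Cauchy–Schwarz inequality gives
$$1\le\Big(\int|\nabla F_k|^2\,t\,dt\Big)\Big(\int_{ce^{-k}}^4\frac{dt}t\Big).$$
Integrating over the angle yields
$$\int_{D_x}|\nabla F_k|^2\,dv\ge\frac{\pi}{3(k+C')}.$$
So (4) fails at $x$. ∎

Thus $O=\{x:r(x)>\pi/2\}$ is open and has full measure in $X^\circ$.

**Proof of Theorem A(1).** Let $x\in O$ and $v(t)=\frac\pi2e^{it}j$. Then $\exp v(t)=e^{it}j$. By (3), the curve $t\mapsto\phi_{v(t)}(x)$ is an integral curve of $\xi_i$, and it has period $2\pi$.

So the time-$2\pi$ flow of $\xi_i$ fixes $\phi_{v(0)}(O)$ pointwise, and this set is open and nonempty. The same flow multiplies $R_w$ by $e^{2\pi iw}$. Hence $R_w\ne0$ implies $w\in\mathbb Z$. ∎

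**Proposition 4.2.** *The fields $\xi_q$ integrate to an action of $\mathbb H^*$ on $X^\circ$. Give $\mathbb H$ the complex structure of left multiplication by $i$. Then each orbit map $s_x(q)=q\cdot x$ extends to a $\mathbb C^*$-equivariant polynomial map $\mathbb H=\mathbb C^2\to X$.*

*Proof.* **Step 1: the action on $O$.** Every unit quaternion has the form $e^{it}\exp v$ with $v\in\mathfrak p$ and $|v|\le\pi/2$. The pair $(e^{it},v)$ is unique unless $|v|=\pi/2$. For $x\in O$, define
$$s_x(e^{it}\exp v)=e^{it}\cdot\phi_v(x).$$
By the preceding proof, this is well defined also when $|v|=\pi/2$. It gives a continuous section over $SU(2)$ of the leaf of $\mathcal F$ through $(1,x)$. That leaf is therefore the graph of $s_x$.

For imaginary $q$, the integral curve of $\xi_q$ through $s_x(\gamma)$ is then $s_x(e^{tq}\gamma)$, which exists for all time. So $O$ is invariant and these fields are complete on $O$. They integrate to an action of $SU(2)$. Together with the dilations, this gives an action of $\mathbb H^*$ on $O$.

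**Step 2: the orbit maps are polynomial.** The differential of $s_x$ at $h\in\mathbb H^*$ sends $qh$ to $\xi_q$. Since $\xi_{iq}=I\xi_q$, the map $s_x$ is holomorphic. It is $\mathbb C^*$-equivariant, so $z_a\circ s_x$ is a homogeneous polynomial of degree $w_a$.

The Taylor coefficients of this polynomial at $1$ are fixed linear combinations of the values $(\xi_{q_1}\cdots\xi_{q_l}z_a)(x)$. These are smooth functions on all of $X^\circ$. So $x\mapsto s_x$ extends to a smooth family of equivariant polynomial maps $\mathbb H\to X$, parametrized by $X^\circ$.

**Step 3: the orbits avoid $Z$.** Fix $\gamma\in SU(2)$ and define $m_\gamma:X^\circ\to X$ by $m_\gamma(x)=s_x(\gamma)$. Give $X^\circ$ the complex structure $I_\gamma$ corresponding to $\gamma^{-1}i\gamma$. Then $m_\gamma$ is holomorphic on $O$, and hence everywhere by continuity.

Since $\operatorname{Hess}\rho=g$, the function $\rho$ is strictly psh for $I_\gamma$. The psh functions $\rho\circ m_\gamma$ and $\rho$ agree almost everywhere, so they agree everywhere. Thus $\rho$ is constant on the fibres of $m_\gamma$, which forces those fibres to be discrete. As $X$ is normal of the same dimension, $m_\gamma$ is open.

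The map $m_\gamma$ is also injective. Otherwise, two disjoint open sets would have overlapping images. A point of the overlap outside the null set $m_\gamma(X^\circ\setminus O)$ would then have two preimages in $O$, which is impossible.

An injective open holomorphic map to a normal space is an open embedding. Hence $m_\gamma(X^\circ)\subset X^\circ$. By continuity, $t\mapsto s_x(e^{tq})$ is a complete integral curve of $\xi_q$ for every $x\in X^\circ$. Therefore $O=X^\circ$. ∎

**Proof of Theorem A(3).** We have $j^{-1}ij=-i$ and $j\zeta=\bar\zeta j$ for $\zeta\in\mathbb C$. So for $f\in R_k$, the function $\overline{f\circ j}$ is holomorphic of weight $k$ on $X^\circ$, and it therefore lies in $R_k$. The formula for the square follows from $j^2=-1$. In particular, $j$ extends to an antiholomorphic algebraic automorphism of $X$. ∎

## 5. Extension across the singular locus

We use standard properties of semialgebraic sets from [BCR].

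**Lemma 5.1.** *The action on $X^\circ$ and the function $\rho$ on $X$ are semialgebraic.*

*Proof.* Let $\mathcal S$ be the affine scheme of $\mathbb C^*$-equivariant polynomial maps $\mathbb H\to X$. It has the antiholomorphic algebraic involution
$$s^\dagger(q)=j^{-1}\cdot s(jq).$$
Its fixed locus $\mathcal S^\dagger$ is a real algebraic set containing every $s_x$. The maps $s_x$ are the twistor lines of $X^\circ$.

The Zariski tangent space of $\mathcal S$ at $s_x$ embeds in $H^0(\mathbb P^1,\mathcal N)$, where $\mathcal N$ is the rank $N$ bundle obtained by descending $s_x^*TX^\circ$ from $\mathbb C^2\setminus0$. The volume form $\sigma^n$ has weight $N$, so $\deg\mathcal N=N$. Each $q\in\mathbb H^*$ acts by a diffeomorphism, so the sections obtained by varying $x$ generate $\mathcal N$. Hence $\mathcal N$ is a sum of line bundles of nonnegative degree, and $h^0(\mathcal N)=2N$.

The fixed space of an antilinear map on a complex vector space of dimension at most $2N$ has real dimension at most $2N$. By the implicit function theorem, $\mathcal S^\dagger$ lies near $s_x$ in a real manifold of dimension at most $2N$. The map $x\mapsto s_x$ is an immersion of a real $2N$-manifold, since $s_x(1)=x$. Its image is therefore open in $\mathcal S^\dagger$.

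The image is also closed in the semialgebraic set $\{s\in\mathcal S^\dagger:s(1)\in X^\circ\}$, where it is defined by $s=s_{s(1)}$. So it is a connected component of that set, and hence is semialgebraic.

It follows that $x\mapsto s_x$, the action, and the fields $\xi_q$ are semialgebraic. The function $\rho=\frac12\sigma(\xi_1,\xi_j)$ is then semialgebraic on $X^\circ$. It is semialgebraic on $X$ because its remaining values are upper limits from $X^\circ$. ∎

**Lemma 5.2.** *The function $\rho$ is locally Hölder continuous on $X\subset\mathbb C^m$.*

*Proof.* It is upper semicontinuous. Suppose that $x$ lies in the closure of $\{\rho\le\rho(x)-\delta\}$ for some $\delta>0$. By the curve selection lemma, there is a real analytic arc $c$ with $c(0)=x$ and $\rho(c(t))\le\rho(x)-\delta$ for small $t>0$.

The arc extends to a holomorphic map from a disc to $X$, and $\rho\circ c$ is subharmonic on that disc. A segment is not thin at its endpoint [Ra, §3.8]. So $\limsup_{t\downarrow0}\rho(c(t))=\rho(x)$, a contradiction.

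Thus $\rho$ is continuous. A continuous semialgebraic function is Hölder on compact semialgebraic sets, by the Łojasiewicz inequality. ∎

**Lemma 5.3.** *Let $h$ be a smooth real function on $X^\circ$ such that $h$ and $|dh|_g$ are bounded on each $B_s$. Then $h$ extends continuously to $X$.*

*Proof.* We first use an argument from [LiY] on the resolution. In a relatively compact coordinate chart of $\widetilde X$, we have
$$i\partial h\wedge\bar\partial h\le C\,i\partial\bar\partial\rho\tag{5}$$
off the exceptional divisor. So the Euclidean gradient $\nabla_0h$ is locally square integrable. The divisor has real codimension two, so $h\in W^{1,2}_{\rm loc}$ across it, and (5) holds there as an inequality of currents.

Let $\alpha$ be a Hölder exponent for $\rho$. Testing (5) against a cutoff function gives, on small Euclidean balls,
$$\int_{B(y,t)}|\nabla_0h|^2\le Ct^{2N-2}\operatorname{osc}_{B(y,2t)}\rho\le Ct^{2N-2+\alpha}.$$
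By Morrey's Dirichlet growth theorem, $h$ extends continuously to $\widetilde X$.

It remains to show that $h$ is constant on the fibres of $\eta$. By Cauchy–Schwarz, (5) also holds for the convolutions $h_\varepsilon$ and $\rho_\varepsilon$ in a chart. Let $c$ be a small holomorphic disc in a fibre. Then $\rho_\varepsilon\circ c$ converges uniformly to a constant. By (5), the Dirichlet energy of $h_\varepsilon\circ c$ tends to $0$ on smaller discs. So its uniform limit $h\circ c$ is constant.

Hence $h$ is constant on each irreducible component of a fibre. The fibres are connected and $\eta$ is proper, so $h$ descends to a continuous function on $X$. ∎

**Proof of Theorem A(2).** Each $\gamma\in SU(2)$ acts isometrically on each $B_s$. By Proposition 3.2, Lemma 5.3 applies to the real and imaginary parts of $x\mapsto z_a(\gamma\cdot x)$. The coefficients of $s_x$ are linear functions of its values at finitely many such $\gamma$. So $x\mapsto s_x$ extends continuously to $X$.

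By density, $q\cdot x=s_x(q)$ is an action of $\mathbb H^*$ on $X$. Its graph is the closure of its graph over $X^\circ$, so it is semialgebraic. The other assertions follow from (1), Proposition 4.2 and Lemmas 5.1 and 5.2. ∎

## 6. Proof of Theorem B

**Part 2.** By Lemma 2.1, we may take $V$ to be a hyperkähler cone $X$. We compute the action of $j$ on $IH^*(X)$ in two ways.

First, choose a path $\gamma_t$ in $SU(2)$, for $t\in\mathbb R$, passing through $1$ and $j$. By Theorem A, the map $(t,x)\mapsto(t,\gamma_t\cdot x)$ is a homeomorphism of $\mathbb R\times X$ that preserves $\mathbb R\times X^\circ$. The intersection complex is topologically invariant [GM]. So this homeomorphism acts on it, extending the natural action on the constant sheaf over $\mathbb R\times X^\circ$. The induced automorphism of $IH^*(\mathbb R\times X)=IH^*(X)$ equals $\gamma_t^*$ for every $t$. Therefore
$$j^*=\mathrm{id}\quad\text{on }IH^*(X,\mathbb C).$$

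Second, $j$ is an algebraic isomorphism between $X$ and its complex conjugate variety. The conjugate variety has the same topological space, the same weight filtration, and the conjugate Hodge filtration. So the complex linear map $j^*$ sends $F^p$ to $\overline{F^p}$.

Together these give $F^p=\overline{F^p}$ for all $p$. On each weight-graded piece, we then have $H^{p,q}=H^{q,p}$ as subspaces. Hence $H^{p,q}=0$ for $p\ne q$. The same argument applies to $H^*(X^\circ)$.

Finally, the contracting $\mathbb C^*$-action identifies $IH^k(X)$ with the local intersection cohomology in degree $k$ at $o$. The former has weights $\ge k$ and the latter has weights $\le k$ [Sa]. So $IH^k(X)$ is pure of weight $k$. Since only types $(p,p)$ occur, it vanishes for odd $k$.

**Part 1.** By [Ka, Theorems 2.3 and 2.5], there are finitely many leaves, all of even dimension, and the normalization $W$ of $\overline S$ is a symplectic variety. The complement of $S$ in $W$ has codimension at least two, so $L$ extends to $W^\circ$. The complex $\mathrm{IC}(\overline S,L)$ is the direct image of $\mathrm{IC}(W,L)$ under a finite map. It therefore suffices to treat a stalk of $\mathrm{IC}(W,L)$. The case where $W$ is a point is trivial.

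By Theorem 0, we may replace $W$ by a hyperkähler cone $X$ and consider the stalk at its vertex. The regular part of a small conical neighbourhood of $o$ is homotopy equivalent to $X^\circ$. So $L$ is given by a representation of the finite group $\pi_1(X^\circ)$.

Let $p:X'\to X$ be the universal cover. Then $\mathrm{IC}(X,L)$ is a summand of a direct sum of copies of $p_*\mathrm{IC}(X')$. The stalk cohomology of this last complex at $o$ is $IH^*(X')$, up to an even shift. Part 2 now applies.

**Part 3.** Hamiltonian flows preserve the leaves and are transitive on each of them. So the stratification is locally trivial, and the simple objects are the complexes $\mathrm{IC}(\overline S,L)$ with $L$ irreducible. Every leaf has finite fundamental group, by [Br] applied to the normalization of its closure, which is a cone.

Let $P,P'$ be simple objects, and let $\iota:T\to V$ be a leaf. By Part 1 and duality, $\iota^*P$ has cohomology in even degrees $\le-\dim T$, and $\iota^!P'$ has cohomology in even degrees $\ge-\dim T$. The only possible contribution to $\operatorname{Ext}^1(\iota^*P,\iota^!P')$ is therefore $H^1(T,L')$ for a local system $L'$. This group vanishes because $\pi_1(T)$ is finite.

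Induction over the strata gives $\operatorname{Ext}^1(P,P')=0$. Perverse sheaves have finite length, so the category is semisimple. ∎

## 7. The Bogomolov decomposition

The de Rham theorem does not split $X^\circ$ globally, since the metric is incomplete. The next proposition replaces it. A related splitting after a finite cover, for parallel foliations arising from a test configuration, is a step in [Od].

**Proposition 7.1.** *Let $X$ be a hyperkähler cone with $X^\circ$ simply connected. Every parallel orthogonal decomposition $TX^\circ=T_1\oplus T_2$ into quaternionic subbundles comes from a product decomposition $X=X_1\times X_2$ of hyperkähler cones.*

*Proof.* **Step 1: a bigrading.** Decompose $E=E_1+E_2$ and $\sigma=\sigma_1+\sigma_2$, and put $\rho_\alpha=\frac12|E_\alpha+\bar E_\alpha|^2$. Then $\rho=\rho_1+\rho_2$. The tensor $\nabla E_\alpha$ is the projection to $T_\alpha^{1,0}$. So $E_1,E_2$ are commuting holomorphic fields. They act on each finite-dimensional space $R_k$, and hence are complete.

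The flow of $i(E_\alpha-\bar E_\alpha)$ preserves $\rho$, so it preserves the norm $\sup_{B_1}|f|$ on $R_k$. Thus $E_\alpha$ is diagonalizable with real eigenvalues.

The flow $\delta_t$ of $E_2+\bar E_2$ preserves the splitting, $\rho_1$ and $\sigma_1$. It multiplies $\rho_2$ and $g|_{T_2}$ by $e^{2t}$. In particular $\delta_t(B_1)\subset B_1$ for $t\le0$, so the eigenvalues of $E_2$ are nonnegative. The same holds for $E_1$.

Put $R^1=\ker E_2$, $R^2=\ker E_1$ and $X_\alpha=\operatorname{Spec}R^\alpha$. The algebras $R^\alpha$ are retracts of $R$ and are integrally closed in $R$. So they are finitely generated and normal. Identify $X_1$ with the image of the retraction $p_1=\lim_{t\to-\infty}\delta_t$, and define $p_2$ likewise.

**Step 2: a finite map.** By continuity of $\rho$, we have $\rho\circ p_\alpha=\rho_\alpha$ on $X^\circ$. So $\rho=\rho\circ p_1+\rho\circ p_2$ on $X$. The fibre of
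$$p=(p_1,p_2):X\to X_1\times X_2$$
over the vertex is therefore $\{o\}$. By the graded Nakayama lemma, $p$ is finite.

Let $f\in R^1$ and $w\in T_2$. Then $df(w)=df(d\delta_t\,w)$, and $|d\delta_t\,w|=e^t|w|$. Letting $t\to-\infty$ and using Proposition 3.2 gives $df(w)=0$. Hence $\dim X_1\le\operatorname{rank}_{\mathbb C}T_1$, and likewise for $X_2$. Since $p$ is finite, equality holds and $p$ is surjective.

**Step 3: no ramification.** By Step 2, the algebras $R^1$ and $R^2$ Poisson commute. The algebra $R^1$ is a Poisson subalgebra because $\delta_t$ preserves $\sigma_1$, and likewise for $R^2$. So $p$ is a Poisson map. In local coordinates at smooth points, the Poisson bivectors $\Pi$ of $X$ and $\Pi'$ of $X_1\times X_2$ satisfy
$$\operatorname{Pf}(\Pi')\circ p=\operatorname{Jac}(p)\operatorname{Pf}(\Pi).$$

Take a prime divisor of $X$ with ramification index $e$, and let $d$ be the vanishing order of $\operatorname{Pf}(\Pi')$ along its image. Since $\operatorname{Pf}(\Pi)$ is a unit, we get $ed=e-1$. So $e=1$ and $d=0$. By purity of the branch locus, $p$ is étale over $X_1^\circ\times X_2^\circ$.

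**Step 4: degree one.** The preimage of $X_1^\circ\times X_2^\circ$ has complement of codimension at least two in $X^\circ$, so it is simply connected. It is therefore the product of the universal covers of $X_1^\circ$ and $X_2^\circ$. Taking normalizations gives $X=X_1'\times X_2'$, with $X'_\alpha$ finite over $X_\alpha$. Since $R^\alpha$ is integrally closed in $R$, we have $X'_\alpha=X_\alpha$.

Thus $p$ is an isomorphism, and $E_\alpha,\rho_\alpha,\sigma_\alpha$ make $X_\alpha$ a hyperkähler cone. ∎

**Proof of Theorem C.** Choose a hyperkähler cone structure as in Lemma 2.1. Since $X^\circ$ is simply connected, its holonomy group is connected. There is a canonical parallel splitting
$$TX^\circ=T_0\oplus T_1\oplus\dots\oplus T_s$$
in which $T_0$ has trivial holonomy, and the holonomy group is a product of groups acting irreducibly on $T_1,\dots,T_s$. This does not require completeness [KN, Chapter IV, §5]. The structures $I,J,K$ commute with holonomy, so they preserve each summand. Repeated use of Proposition 7.1 splits $X$ accordingly.

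For $\alpha\ge1$, the factor is Ricci-flat and irreducible, so it is not locally symmetric. By Berger's classification, its holonomy is the full compact symplectic group.

On the factor with trivial holonomy, contract a parallel unitary coframe with $E$. This gives regular functions of weight one whose differentials are that coframe. They define a map to a vector space that pulls back the flat potential to $\rho$. The map is therefore finite, and it is étale on the regular locus. By purity of the branch locus, it is an isomorphism.

The connected group $\lambda(S^1)$ acts by isometries, so it preserves each summand $T_\alpha$. Hence $\lambda$ commutes with the corresponding Euler fields and acts factor by factor. On the flat factor it acts linearly, $\lambda(S^1)$ is unitary, and $J$ permutes the weight spaces. So that factor is an orthogonal sum of $\lambda$-stable planes $\mathbb Cw\oplus\mathbb CJw$, with $w$ a weight vector.

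Finally, a $2$-form of weight $2$ on a factor is parallel, by Theorem 0(2). On $\mathbb C^2$, it is a multiple of the symplectic form. The same holds on a factor with holonomy $Sp(d)$, because the $Sp(d)$-invariants in $\Lambda^2(\mathbb C^{2d})^*$ form a line. ∎

**Example 7.2 (the grading matters).** Let $X$ be the variety of traceless $3\times3$ matrices $(x_{ab})$ of rank at most one, with the Kirillov–Kostant form $\sigma$. It has dimension four, and its regular locus is simply connected [Nag, Corollary 6.2]. Its only singular point is the origin, so it is not a nontrivial product.

Give $X$ the positive grading
$$\deg x_{ab}=2+c_a-c_b,\qquad(c_1,c_2,c_3)=(0,1,1).$$
The form $\sigma$ has weight $2$, while $x_{12}$ and $x_{13}$ have weight $1$. So
$$\sigma'=\sigma+dx_{12}\wedge dx_{13}$$
is closed of weight $2$. Since $\{x_{12},x_{13}\}=0$, we have $\sigma'^2=\sigma^2$, so $\sigma'$ is symplectic. It is not proportional to $\sigma$, because $dx_{12}\wedge dx_{13}$ has generic rank two.

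With this grading, $X$ is its own universal cover and is not a product of irreducible conical symplectic varieties.
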